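\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Gl}{\operatorname{GL}}
\newcommand{\Sl}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dlog}{d\!\log}
\newcommand{\git}{/\!/}
\newcommand\dgal[1]{\left\{\!\!\left\{#1\right\}\!\!\right\}}

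\begin{document}

\title{Fusion and log Calabi--Yau compactifications of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the character varieties of surfaces are log Calabi--Yau with maximal boundary, for every connected reductive group, every genus and all conjugacy classes at the punctures. The same holds for all multiplicative quiver varieties. The proof rests on two properties that survive fusion: the quasi-Poisson bracket is quadratic, and the $2$-form is determined by the moment map up to logarithmic forms. We deduce that the dual complex at infinity is a rational homology sphere, as predicted by the geometric P=W conjecture.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\C$, and $G$ denotes a connected reductive group. Given integers $g,m\geq 0$ and conjugacy classes $C_1,\ldots,C_m\subset G$, the corresponding \emph{character variety} is the affine quotient
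\begin{equation}\label{Eq:Char}
\Big\{(a_i,b_i,c_j)\in G^{2g}\times \overline{C}_1\times\cdots\times\overline{C}_m \ \Big|\ [a_1,b_1]\cdots[a_g,b_g]\,c_1\cdots c_m=1\Big\}\git G\,.
\end{equation}
By a \emph{compactification} of a normal affine variety $X$ we mean a normal projective variety $\Xb\supset X$ together with the reduced divisor $D=\Xb\setminus X$. It is \emph{log Calabi--Yau} if
\begin{equation}\label{Eq:CY}
K_{\Xb}+D\sim 0\qquad\text{and}\qquad (\Xb,D)\text{ is log canonical}.
\end{equation}
Such a pair has a dual complex $\DD(\Xb,D)$, well defined up to PL homeomorphism \cite{dFKX,KX}. The boundary is called \emph{maximal} if this complex has dimension $\dim X-1$.

A folklore conjecture asserts that character varieties have log Calabi--Yau compactifications, see \cite{Si,Wh,MMS}. It would place them among the spaces of mirror symmetry for log Calabi--Yau varieties \cite{GHK}. It also underlies the geometric P=W conjecture \cite{KNPS,MMS}, which predicts in particular that the dual complex is a sphere. For $G=\Sl_2$ and $m\geq1$, Whang \cite{Wh} showed that a compactification defined by word length satisfies $K_{\Xb}+D\sim0$. Arg\"uz and Bousseau \cite{AB} obtained dlt log Calabi--Yau compactifications for $\Sl_2$, including closed surfaces. Mauri, Mazzon and Stevenson \cite{MMS} treated $\Gl_1$, as well as $\Gl_n$ and $\Sl_n$ on the closed torus. In higher rank, the main source of information has been the existence of toric charts \cite{FG,Me,Su}, which requires a puncture with regular monodromy. To our knowledge the conjecture was open in general, and already for $\Sl_3$ on a closed surface of genus two. The aim of this paper is to prove it.

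\begin{thm}\label{ThmIntro}
\emph{(cf. Theorems \ref{ThmCY} and \ref{ThmDual})} Let $X$ be the normalisation of an irreducible component of a character variety \eqref{Eq:Char}, or of an affine multiplicative quiver variety, and assume that $d=\dim X>0$. Then $X$ has a log Calabi--Yau compactification with maximal boundary. Its dual complex has the rational homology of the sphere $S^{d-1}$.
\end{thm}

No genericity is assumed, the classes need not be semisimple, and $X$ may consist of reducible representations. When $X$ is $\Q$-factorial, for instance smooth, the compactification can be chosen dlt. We do not prove that the dual complex is always a sphere.

The idea comes from Fairon's treatment of fusion \cite{F}. Extending a construction of Van den Bergh \cite{VdB1}, he showed that one can identify two idempotents in an arbitrary double quasi-Poisson algebra, and that this changes the double bracket by an explicit term which does not depend on the bracket one started from. For example, if $x$ and $y$ belong to two algebras whose units are identified, then
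\begin{equation}\label{Eq:FusIntro}
\dgal{x,y}=\tfrac12\,(yx\otimes 1+1\otimes xy-x\otimes y-y\otimes x)\,.
\end{equation}
What matters to us is that this term is \emph{quadratic} in the generators, however singular the two algebras are. Hence a bracket assembled by fusion from quadratic pieces does not increase word length. It then extends to the word length compactification, where it is tangent to the boundary. Its Pfaffian vanishes there, so the symplectic volume form $\Omega$ has \emph{at least} a simple pole along every boundary divisor. For the opposite inequality we follow the $2$-form through fusion. Its correction term is a group cocycle, which becomes a coboundary modulo the forms $\dlog u\wedge\dlog v$. This shows that $\Omega$ has \emph{at most} a simple pole along any divisor, and \eqref{Eq:CY} follows.

Several ingredients have precedents. Word length compactifications appear in \cite{Wh}, and extensions of (quasi-)Poisson structures to wonderful compactifications appear in \cite{BLR,Ba}. The expression of the symplectic form through a group cocycle is classical \cite{We}, and its relation to $K_2$ was developed by Fock and Goncharov \cite{FG}. The singularities of $X$ itself have been studied in \cite{BS,KS}; we prove what we need about them so as to cover every $G$.

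\medskip

The paper is organised as follows. Section \ref{fusion} recalls fusion, states the main theorems for any space built from three kinds of blocks, and proves them. Section \ref{appli} specialises to character varieties and multiplicative quiver varieties. Two computations are deferred to the appendices.

\section{Compactification of reduced fusion spaces}\label{fusion}

Every group is given with a closed embedding in some $\Gl_N$, which is block diagonal in the case of a product. We use the trace form on its Lie algebra, which is non-degenerate, and we fix an orthonormal basis $(\varepsilon_\alpha)$. For invertible matrices $x,y$ of functions, we set
\begin{equation}\label{Eq:beta}
\beta(x,y)=\tr\big(x^{-1}dx\wedge dy\,y^{-1}\big)\,.
\end{equation}
Recall that $\tr(\theta\wedge\theta)=0$ for every matrix $\theta$ of $1$-forms.

\subsection{Preliminary results}

\subsubsection{Quasi-Hamiltonian varieties}
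A quasi-Hamiltonian $G$-variety is a smooth $G$-variety with an invariant $2$-form $\omega$ and an equivariant moment map $\Phi$ to $G$, subject to the axioms of \cite{AMM}. It carries an invariant quasi-Poisson bracket $\{-,-\}$ by \cite[Theorem 10.3]{AKSM}. For the complex algebraic setting, see \cite{Bo,VdB2}. We only use the following facts from \cite{AMM} and \cite[\S\S5, 10]{AKSM}.
\begin{enumerate}
\item[(H1)] On a smooth $G$-stable subvariety where $\Phi$ is constant, the restriction of $\omega$ is annihilated by the vector fields of the action.
\item[(H2)] If $f$ is an invariant function, the vector field $v_f=\{f,-\}$ annihilates $\Phi$, and $\iota_{v_f}\omega=\pm df$. The sign depends only on conventions.
\item[(H3)] Products are quasi-Hamiltonian. If the group is $G_1\times G_1\times G'$ and $\Phi=(\Phi_1,\Phi_2,\Phi')$, then \emph{fusion} gives a quasi-Hamiltonian structure for $G_1\times G'$, where $G_1$ acts diagonally, with
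\begin{equation}\label{Eq:Fus}
\Phi^{fus}=(\Phi_1\Phi_2,\Phi')\,,\qquad \omega^{fus}=\omega+\tfrac12\beta(\Phi_1,\Phi_2)\,.
\end{equation}
The bivector changes by $-\frac12\sum_\alpha \varepsilon^1_\alpha\wedge\varepsilon^2_\alpha$, where $\varepsilon^1_\alpha,\varepsilon^2_\alpha$ are the vector fields generating the actions of the two copies of $G_1$.
\end{enumerate}
On representation spaces of an algebra, a double bracket induces a bracket through
\begin{equation}\label{Eq:Rep}
\{x_{ij},y_{kl}\}=\dgal{x,y}'_{kj}\dgal{x,y}''_{il}\,,
\end{equation}
and the correction in (H3) is induced by the double bracket $\dgal{-,-}_{fus}$ of \cite[Theorem 2.14, Lemma 2.19]{F}.

\subsubsection{The blocks} We consider three kinds of blocks.

\smallskip
\noindent (B1) \emph{The closure $\overline{C}$ of a conjugacy class in $G$.} The moment map is the inclusion. Fix $c\in C$. Writing a point of $C$ as $hch^{-1}$ and $\theta=h^{-1}dh$, the $2$-form on $C$ is
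\begin{equation}\label{Eq:omC}
\omega=-\tfrac12\tr(\theta\wedge c\,\theta c^{-1})\,.
\end{equation}
The bracket comes from the bivector $\frac12\sum_\alpha\varepsilon_\alpha^R\wedge\varepsilon_\alpha^L$ on $G$. This bivector is tangent to all conjugacy classes, so it defines a bracket on $\OO(\overline{C})$.

\smallskip
\noindent (B2) \emph{The double $G\times G$.} It is a space for the group $G\times G$, with
\begin{equation}\label{Eq:omD}
\Phi(a,b)=(ab,a^{-1}b^{-1})\,,\qquad \omega=\tfrac12\beta(a,b)+\tfrac12\beta(a^{-1},b^{-1})\,.
\end{equation}
Its bivector is a combination, with constant coefficients, of exterior products of left- and right-invariant vector fields \cite[\S5]{AKSM}.

\smallskip
\noindent (B3) \emph{The Van den Bergh space.} It consists of the matrices $a,b$ of sizes $n_1\times n_2$ and $n_2\times n_1$ such that $g_1=1+ab$ and $g_2=1+ba$ are invertible. The group is $\Gl_{n_1}\times\Gl_{n_2}$, and
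\begin{equation}\label{Eq:omV}
\Phi=(g_1,g_2^{-1})\,,\qquad\omega=\tfrac12\tr(g_1^{-1}da\wedge db)-\tfrac12\tr(g_2^{-1}db\wedge da)\,.
\end{equation}
Up to sign, the bracket is induced by the double bracket on the localised double of the one-arrow quiver given by
\begin{equation}\label{Eq:brV}
\dgal{a,a}=\dgal{b,b}=0\,,\qquad \dgal{a,b}=e_2\otimes e_1+\tfrac12(ba\otimes e_1+e_2\otimes ab)\,.
\end{equation}
See \cite[Theorem 6.5.1]{VdB1}, \cite[Proposition 8.3.1]{VdB2} and \cite{Y}.

\smallskip
A \emph{fusion space} is an affine variety $M$ obtained from a product of blocks by a sequence of fusions. From now on $G$ denotes the group acting on $M$. We let $M^\circ\subset M$ be the dense open subset obtained by replacing each $\overline{C}$ by $C$. It is quasi-Hamiltonian, while $\Phi$ and the bracket are defined on the whole of $M$.

\subsection{Main theorems}

Fix a fusion space $M$ and a central element $q\in G$. Let $X_0$ be an irreducible component of $\Phi^{-1}(q)\git G$ with its reduced structure, and let $X$ be its normalisation. We assume that $d=\dim X>0$. We will see in Lemma \ref{LemSymp} that $\omega$ induces a symplectic form $\omega_X$ on a dense open subset of $X$. In particular $d$ is even, and we put $\Omega=\omega_X^{d/2}$. A \emph{divisor over} $\Xb$ is a prime divisor on a normal variety equipped with a birational morphism to $\Xb$.

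\begin{thm}\label{ThmCY}
There is a compactification $(\Xb,D)$ of $X$ such that $D$ is the support of an effective ample Cartier divisor, and:
\begin{enumerate}
\item $\dv(\Omega)=-D$;
\item $\ord_E\Omega\geq-1$ for every divisor $E$ over $\Xb$;
\item $\ord_E\Omega\geq0$ if moreover the centre of $E$ meets $X$.
\end{enumerate}
In particular, $(\Xb,D)$ is log Calabi--Yau.
\end{thm}

\begin{thm}\label{ThmDual}
Let $(\Xb,D)$ be as in Theorem \ref{ThmCY}.
\begin{enumerate}
\item The variety $\Xb$ is of Fano type, hence rationally connected. Any resolution of $X$ has logarithmic Kodaira dimension zero.
\item Some small $\Q$-factorialisation of $X$ has a dlt log Calabi--Yau compactification. If $X$ is $\Q$-factorial, then $X$ itself has one.
\item The complex $\DD(\Xb,D)$ has dimension $d-1$, and it has the rational homology of $S^{d-1}$.
\item If there is a birational morphism $(\C^\times)^d\to X$, then $\DD(\Xb,D)$ is PL homeomorphic to $S^{d-1}$.
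\end{enumerate}
\end{thm}

\subsection{Preparation for the proofs}

We establish three properties of fusion spaces. Each one is checked on the blocks, and then shown to survive fusion.

\subsubsection{The bracket is quadratic}
For a subspace $V\subset\OO(M)$, let $V^k$ be the span of the products of $k$ elements of $V$.

\begin{prop}\label{PrQuad}
There is a finite-dimensional $G$-stable subspace $V\subset\OO(M)$ which contains $1$, generates $\OO(M)$, and satisfies $\{V,V\}\subset V^2$. Consequently $\{V^k,V^l\}\subset V^{k+l}$.
\end{prop}
\begin{proof}
On (B1) and (B2), take the span of $1$ and of the matrix entries of the group elements and of their inverses. Left- and right-invariant vector fields preserve the span of these functions on $G$, which gives the claim.

On (B3), take the span of $1$ and of the entries of $a,b,g_1^{\pm1},g_2^{\pm1}$. By \eqref{Eq:Rep}, it suffices to write the double bracket of two of these generators as a sum of tensors involving at most two generators each. For $a$ and $b$ this is \eqref{Eq:brV}. Each remaining generator is $\Phi_s^{\pm1}$ for $s\in\{1,2\}$. The moment map identity and the derivation rule give, for any $y$,
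\begin{equation*}
\dgal{\Phi_s^{\pm1},y}=\pm\tfrac12\big(ye_s\otimes\Phi_s^{\pm1}-e_s\otimes\Phi_s^{\pm1}y+y\Phi_s^{\pm1}\otimes e_s-\Phi_s^{\pm1}\otimes e_sy\big)\,,
\end{equation*}
which has the required form.

For a product, take the sum of the subspaces. For a fusion, keep the same $V$. It is preserved by $\varepsilon^1_\alpha$ and $\varepsilon^2_\alpha$, so the correction in (H3) maps $V\times V$ to $V^2$. The last statement follows from the Leibniz rule.
\end{proof}

\subsubsection{The $2$-form modulo logarithmic forms}
Let $K\supset\C$ be a field, and let $\LL_K\subset\Omega^2_{K/\C}$ be the $\C$-span of the forms $\dlog u\wedge\dlog v$ with $u,v\in K^\times$. We write $\equiv$ for equality modulo $\LL_K$, and we set $\Gl(K)=\bigcup_n\Gl_n(K)$ and $\Sl(K)=\bigcup_n\Sl_n(K)$.

\begin{lem}\label{LemSigma}
There is a map $\sigma:\Gl(K)\to\Omega^2_{K/\C}/\LL_K$ such that
\begin{equation}\label{Eq:sigma}
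\sigma(xy)\equiv\sigma(x)+\sigma(y)-\beta(x,y)\,.
\end{equation}
It vanishes on $\Gl(\C)$, and on the block matrices $\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\b&1\end{smallmatrix}\right)$. Moreover $\sigma(x^{-1})\equiv-\sigma(x)$ and $\sigma(\diag(x,y))\equiv\sigma(x)+\sigma(y)$.
\end{lem}
\begin{proof}
The Leibniz rule gives $\beta(x,y)+\beta(xy,z)=\beta(x,yz)+\beta(y,z)$, so $\beta$ is a $2$-cocycle with trivial coefficients. The group $\Sl(K)$ is perfect, so a $2$-cocycle on it is a coboundary as soon as it vanishes on $H_2(\Sl(K),\Z)=K_2(K)$. The latter group is generated by the Steinberg symbols \cite[\S\S5, 8, 9]{Mi}. These are the classes of the cycles $[x|y]-[y|x]$ with $x=\diag(u,u^{-1},1)$ and $y=\diag(v,1,v^{-1})$. On such a cycle, $\beta$ takes the value $2\,\dlog u\wedge\dlog v\equiv0$. This gives $\sigma$ on $\Sl(K)$.

Since $\beta$ vanishes when one argument is constant, $\sigma$ restricts to a homomorphism on the perfect group $\Sl(\C)$. So it vanishes there, and it is invariant under left and right multiplication by $\Sl(\C)$. For $x\in\Gl_n(K)$, set $\sigma(x)=\sigma(\diag(x,\det x^{-1}))$. This is unchanged when $n$ increases, by the invariance just noted. Adding the extra diagonal entry changes $\beta(x,y)$ by $\dlog\det x\wedge\dlog\det y$, so \eqref{Eq:sigma} holds on $\Gl(K)$. Clearly $\sigma$ vanishes on $\Gl(\C)$, hence it is invariant under conjugation by constant matrices.

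The last two formulas now follow from $\beta(x,x^{-1})=0$ and $\beta(\diag(x,1),\diag(1,y))=0$. Finally, $a\mapsto\sigma\left(\begin{smallmatrix}1&a\\0&1\end{smallmatrix}\right)$ is additive, because $\beta$ vanishes on this subgroup. It is also invariant under $a\mapsto2a$, by conjugation, so it is zero. The lower triangular case is the same.
\end{proof}

\begin{prop}\label{PrLog}
If $K$ is algebraically closed and $x\in M^\circ(K)$, then $2\,x^\ast\omega\equiv-\sigma(\Phi(x))$.
\end{prop}
\begin{proof}
On (B1), write $x=hch^{-1}$ with $h\in G(K)$. By Lemma \ref{LemSigma},
\begin{equation*}
\sigma(hch^{-1})\equiv\sigma(hc)+\sigma(h^{-1})-\beta(hc,h^{-1})\equiv\tr(c^{-1}\theta c\wedge\theta)\,,
\end{equation*}
which is $-2\omega$ by \eqref{Eq:omC}. On (B2), we have $\sigma(ab)+\sigma(a^{-1}b^{-1})\equiv-\beta(a,b)-\beta(a^{-1},b^{-1})$, which is $-2\omega$ by \eqref{Eq:omD}. The block (B3) is treated in Appendix \ref{App:VdB}. Both sides of the identity are additive under products. Under fusion, both sides increase by $\beta(\Phi_1,\Phi_2)$, by \eqref{Eq:Fus} and \eqref{Eq:sigma}.
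\end{proof}

\subsubsection{Extension of the $2$-form}

\begin{prop}\label{PrExt}
There is a proper surjective morphism $\widetilde M\to M$ from a smooth variety such that the pullback of $\omega$ extends to a regular $2$-form $\widetilde\omega$ on $\widetilde M$.
\end{prop}
\begin{proof}
The blocks (B2) and (B3) are smooth, and (B1) is treated in Appendix \ref{App:Class}. The property passes to products. It passes to fusions because $\Phi_1,\Phi_2$ are defined on all of $M$, so that $\beta(\Phi_1,\Phi_2)$ pulls back to a regular form.
\end{proof}

\subsubsection{The symplectic form}
We use the following standard fact. In characteristic zero, a derivation of a noetherian ring which preserves an ideal also preserves the minimal primes over it.

\begin{lem}\label{LemSymp}
The bracket descends to $\OO(X_0)$. After possibly replacing each conjugacy class by a class contained in its closure, there is an irreducible closed $G$-stable subvariety $Z\subset\Phi^{-1}(q)$ with $Z\git G=X_0$, and a smooth dense open subset $U\subset X_0$, with the following properties. The preimage $Z_U$ of $U$ is smooth and lies in $M^\circ$. The restriction of $\omega$ to $Z_U$ is the pullback of a $2$-form $\omega_X$ on $U$, which is inverse to the bracket up to sign.
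\end{lem}
\begin{proof}
Let $I\subset\OO(M)$ be the ideal generated by the entries of $\Phi-q$, and let $\mathfrak a\subset\OO(M)^G$ be the prime ideal of $X_0$. It is minimal over $I^G$. For $f\in\OO(M)^G$, the derivation $v_f$ commutes with $G$ and preserves $I$ by (H2). Hence it preserves $I^G$ and $\mathfrak a$, and the bracket descends.

Let $\mathsf R:\OO(M)\to\OO(M)^G$ be the Reynolds operator, and put
\begin{equation*}
J=\{h\in\OO(M)\mid \mathsf R(hh')\in\mathfrak a\text{ for all }h'\in\OO(M)\}\,.
\end{equation*}
This is the largest $G$-stable ideal whose invariants lie in $\mathfrak a$. Thus $J\supset I$ and $J^G=\mathfrak a$. The minimal primes over $J$ are $G$-stable since $G$ is connected, and the invariants of one of them lie in $\mathfrak a$. Therefore $J$ is prime. It is preserved by $v_f$, because
$\mathsf R(v_f(h)h')=v_f(\mathsf R(hh'))-\mathsf R(h\,v_f(h'))$.

Let $Z$ be the variety defined by $J$. A class closure contains finitely many classes, so the general point of $Z$ lies in one definite class for each block (B1). We replace the original classes by these. This affects neither $X_0$ nor its bracket, and now $Z$ meets $M^\circ$.

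By maximality of $J$, no proper closed $G$-stable subset of $Z$ dominates $X_0$. Apply this to $Z\setminus M^\circ$, to the singular locus of $Z$, and to the union of the orbits of non-maximal dimension. We obtain a dense open subset $U$ such that $Z_U$ is smooth, lies in $M^\circ$, and consists of orbits of equal dimension. These orbits are closed, so they are the fibres of $Z_U\to U$. After shrinking $U$, this morphism and $U$ are smooth. By (H1) and invariance, $\omega$ descends to a form $\omega_X$ on $U$. Since $v_f$ is tangent to $Z_U$, (H2) gives $\iota_{\{f,-\}}\omega_X=\pm df$ for all $f\in\OO(X_0)$. These $df$ span the cotangent spaces of $U$, which proves the last claim.
\end{proof}

We shall also need to compare orders of poles. The order of a differential form along a divisor is the least order of its coefficients in a local frame at the generic point.

\begin{lem}\label{LemOrd}
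Let $p:W\to Y$ be a dominant morphism of normal varieties with $\dim Y=d$, and let $\Omega$ be a non-zero rational $d$-form on $Y$. Assume that a prime divisor $E'\subset W$ dominates a prime divisor $E\subset Y$, with ramification index $e$. Then
\begin{equation*}
1+\ord_{E'}p^\ast\Omega=e\,(1+\ord_E\Omega)\,.
\end{equation*}
\end{lem}
\begin{proof}
Take local coordinates $s,x_2,\ldots,x_d$ at the generic point of $E=\{s=0\}$, and a local equation $s'$ of $E'$. Up to a unit, $\Omega=s^{k+1}\dlog s\wedge dx_2\wedge\cdots\wedge dx_d$ with $k=\ord_E\Omega$. Now $\dlog s-e\,\dlog s'$ is regular along $E'$. Moreover $ds'\wedge dx_2\wedge\cdots\wedge dx_d$ does not vanish along $E'$, because the $x_i$ remain algebraically independent on $E'$. The formula follows.
\end{proof}

\subsection{The compactification and the bracket}\label{ss:upper}

We start the proof of Theorem \ref{ThmCY}. Take $V$ as in Proposition \ref{PrQuad}, and let $A_k\subset\OO(X_0)$ be the image of $(V^k)^G$, with $A_0=\C$. This is an increasing and exhaustive filtration such that
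\begin{equation}\label{Eq:Filt}
A_kA_l\subset A_{k+l}\,,\qquad\{A_k,A_l\}\subset A_{k+l}\,.
\end{equation}
The Rees algebra $\mathcal R=\bigoplus_kA_kt^k$ is a quotient of $\operatorname{Sym}(V)^G$, so it is finitely generated. The projective variety $\operatorname{Proj}\mathcal R$ contains $X_0$ as the locus $t\neq0$. We define $\Xb$ to be its normalisation. It is a compactification of $X$, and a power of $t$ cuts out an ample Cartier divisor $H$ with support $D$.

\begin{prop}\label{PrUpper}
Let $E\subset\Xb$ be a prime divisor. Then $\ord_E\Omega\leq0$, and $\ord_E\Omega\leq-1$ if $E\subset D$.
\end{prop}
\begin{proof}
The variety $\operatorname{Proj}\mathcal R$ is covered by the spectra of the rings $B_h=\bigcup_kh^{-k}A_{nk}$, where $n\geq1$ and $0\neq h\in A_n$. In such a chart, the boundary is the zero set of $z=1/h$. For $f\in A_{nk}$ and $f'\in A_{nl}$, we have
\begin{equation*}
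\Big\{\frac f{h^k},\frac{f'}{h^l}\Big\}=\frac{h\{f,f'\}-kf\{h,f'\}-lf'\{f,h\}}{h^{k+l+1}}\,,\qquad
\Big\{z,\frac f{h^k}\Big\}=-z\,\frac{\{h,f\}}{h^{k+1}}\,.
\end{equation*}
By \eqref{Eq:Filt}, this gives $\{B_h,B_h\}\subset B_h$ and $\{z,B_h\}\subset zB_h$.

We pass to the normalisation as in \cite{Ka}. Choose a chart which meets the image of $E$. Since normalisation is finite, we can find $x_2,\ldots,x_d\in B_h$ which restrict to a transcendence basis of $\C(E)$. Together with a local equation $s$ of $E$, they form coordinates at the generic point of $E$. A derivation of a finitely generated domain over $\C$ preserves its integral closure \cite{Se}. So the derivations $\{x_i,-\}$ preserve the local ring $\OO_{\Xb,E}$, and all brackets between the coordinates are regular along $E$. By Lemma \ref{LemSymp},
\begin{equation*}
\Omega=\text{const}\cdot\operatorname{Pf}^{-1}\,ds\wedge dx_2\wedge\cdots\wedge dx_d\,,
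\end{equation*}
where $\operatorname{Pf}$ is the Pfaffian of the matrix of these brackets. Thus $\ord_E\Omega\leq0$.

If $E\subset D$, then $z=us^e$ for a unit $u$ and some $e\geq1$. The functions $\{x_i,z\}/z$ and $\{x_i,u\}/u$ are regular along $E$, hence so is $\{x_i,s\}/s$. A whole row of the matrix is then divisible by $s$, so $\operatorname{Pf}$ vanishes along $E$.
\end{proof}

\subsection{The compactification and the $2$-form}\label{ss:lower}

Let $E\subset Y$ be a divisor over $\Xb$.

\emph{Proof of Theorem \ref{ThmCY}(2).} Let $K$ be an algebraic closure of $\C(X)$, and choose $x\in Z(K)$ above the generic point of $X_0$. Then $x^\ast\omega=\omega_X$, and $\Phi(x)=q$ is constant. Lemma \ref{LemSigma} and Proposition \ref{PrLog} give $\omega_X\in\LL_K$. Hence there is a finite extension $K_1$ of $\C(X)$ over which
\begin{equation}\label{Eq:OmLog}
\Omega=\sum_i\lambda_i\,\dlog f_{i1}\wedge\cdots\wedge\dlog f_{id}\,,\qquad\lambda_i\in\C\,,\quad f_{ij}\in K_1^\times\,.
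\end{equation}
Each term has at most a simple pole along any divisor of the normalisation of $Y$ in $K_1$. By Lemma \ref{LemOrd}, $\ord_E\Omega\geq-1$.

\smallskip
\emph{Proof of Theorem \ref{ThmCY}(3).} After shrinking $Y$, we may assume that it is smooth and affine, that it maps to $X$, and that $E=\dv(s)$ for a function $s$. Taking invariants commutes with base change, so $Z\times_{X_0}Y\to Y$ is the affine quotient by $G$. It therefore maps closed $G$-stable subsets to closed subsets. In particular, the irreducible component $Z_1$ which dominates $Y$ maps \emph{onto} $Y$.

Let $W$ be the normalisation of a component of $Z_1\times_M\widetilde M$ dominating $Z_1$, with $\widetilde M$ as in Proposition \ref{PrExt}. Then $W\to Z_1$ is proper and surjective, so $p:W\to Y$ is surjective. Some component $E'$ of the divisor of $p^\ast s$ must then dominate $E$. By Lemma \ref{LemSymp}, $p^\ast\Omega$ is the pullback of the regular form $\widetilde\omega^{d/2}$, so $\ord_{E'}p^\ast\Omega\geq0$. Lemma \ref{LemOrd} gives $1+\ord_E\Omega>0$.

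\smallskip
\emph{End of the proof.} Combining (2) and (3) with Proposition \ref{PrUpper}, we get $\dv(\Omega)=-D$. Thus $K_{\Xb}+D\sim0$, and the discrepancy of $(\Xb,D)$ along any divisor $E$ over $\Xb$ is $\ord_E\Omega$. By (2), the pair is log canonical. \qed

\subsection{The dual complex}

We prove Theorem \ref{ThmDual}.

(1) By Theorem \ref{ThmCY}(3), every divisor of discrepancy $-1$ has its centre in $D=\operatorname{Supp}H$. So $(\Xb,D-\epsilon H)$ is klt for small rational $\epsilon>0$, and $-(K_{\Xb}+D-\epsilon H)\sim_\Q\epsilon H$ is ample. This means that $\Xb$ is of Fano type. It is rationally connected by \cite{Zh}. It also has rational singularities, and $H^i(\Xb,\OO)=0$ for $i>0$ by Kawamata--Viehweg vanishing.

Now let $(Y,B)$ be an snc compactification of a resolution of $X$, with a morphism $Y\to\Xb$. By Theorem \ref{ThmCY}(2) and (3), $\Omega^k$ is a section of $k(K_Y+B)$ for all $k\geq1$. Any other section is $f\Omega^k$ where, by Theorem \ref{ThmCY}(1), the function $f$ has no pole on $\Xb$. So these spaces of sections are one-dimensional.

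\smallskip
(2) A log canonical pair has a projective crepant $\Q$-factorial dlt modification $(Y',D')\to(\Xb,D)$, all of whose exceptional divisors have discrepancy $-1$ \cite[\S1.4]{Ko}. Here $D'$ is reduced and $K_{Y'}+D'\sim0$. By Theorem \ref{ThmCY}(3), the morphism is small over $X$. The preimage of $D$ is the support of the pullback of $H$, so it equals $D'$. Finally, a small projective birational morphism onto a $\Q$-factorial variety is an isomorphism.

\smallskip
(3) Choose a smooth dense open subset $U\subset X$ and a finite \'etale cover $U_1\to U$ with function field $K_1$, on which all the $f_{ij}$ in \eqref{Eq:OmLog} are invertible. We use Deligne's mixed Hodge structures \cite{D}. The class of each form $\dlog f_{i1}\wedge\cdots\wedge\dlog f_{id}$ lies in $F^d$ and in $(2\pi\sqrt{-1})^dH^d(U_1,\Q)$, hence in $F^d\cap\overline F{}^d$. Pullback to $U_1$ is injective and strict, so $[\Omega]\in F^d\cap\overline F{}^d$ already in $H^d(U,\C)$.

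Take an snc compactification $(Y,B)$ of $U$ which maps to $\Xb$. The form $\Omega$ is logarithmic on $(Y,B)$, and logarithmic forms inject in cohomology, so $[\Omega]\neq0$. Since $F^d\cap\overline F{}^d\cap W_{2d-1}=0$, the image of $[\Omega]$ in $\operatorname{gr}^W_{2d}$ is non-zero. In other words, $\Omega$ has a non-zero iterated residue at some point where $d$ components of $B$ meet.

These components belong to the polar divisor $S$ of $\Omega$ on $Y$. The dual complex of $S$ is $\DD(\Xb,D)$, and it is also the dual complex of $D'$ \cite{dFKX,KX}. So this complex has dimension $d-1$. The iterated residues of $\Omega$ form a non-zero $(d-1)$-chain on it. This chain is a cycle, by the residue theorem on the one-dimensional strata of $S$. Hence the Betti number in degree $d-1$ is at least one.

Conversely, $H^i(\DD(\Xb,D),\C)$ embeds in $H^i(D',\OO_{D'})$ for all $i$ \cite[\S4]{KX}. The klt variety $Y'$ has rational singularities, so $H^i(Y',\OO)=0$ for $i>0$ by (1). As $\OO(-D')\simeq\OO(K_{Y'})$, Serre duality shows that the cohomology of $\OO(-D')$ is $\C$ in degree $d$ and zero otherwise. The exact sequence
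\begin{equation*}
0\longrightarrow\OO(-D')\longrightarrow\OO_{Y'}\longrightarrow\OO_{D'}\longrightarrow0
\end{equation*}
then shows that $H^i(D',\OO_{D'})$ is $\C$ for $i=0,d-1$ and zero otherwise. This proves the claim.

\smallskip
(4) By Theorem \ref{ThmCY}(2) and (3), the pullback of $\Omega$ to $(\C^\times)^d\subset\mathbb P^d$ is regular, with at most simple poles along the coordinate hyperplanes. It is therefore a constant multiple of $\dlog z_1\wedge\cdots\wedge\dlog z_d$. So $(\Xb,D)$ is crepant birational to $\mathbb P^d$ with its toric boundary, whose dual complex is the boundary of a $d$-simplex. We conclude by the crepant birational invariance of the dual complex \cite[Proposition 11]{dFKX}. \qed

\section{Applications}\label{appli}

\subsection{Character varieties}

Fusing the two factors of the group in (B2) gives $G\times G$ with the conjugation action and the moment map $[a,b]$. We fuse $g$ copies of this space with $\overline C_1,\ldots,\overline C_m$. The reduction of the resulting fusion space at $q=1$ is \eqref{Eq:Char}, so we obtain the first case of Theorem \ref{ThmIntro}.

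\begin{cor}
Theorems \ref{ThmCY} and \ref{ThmDual} hold for the normalisation of every positive-dimensional irreducible component of \eqref{Eq:Char}.
\end{cor}

Taking $m=0$ gives closed surfaces, and taking $m=1$ with $C_1$ central gives their twisted character varieties. One may also prescribe only the images of the $c_j$ in $G\git G$, as in \cite{Wh}, since each fibre of $G\to G\git G$ is a finite union of class closures.

For $G=\Gl_n$, the space $A_k$ is spanned by the products of traces of words in $a_i^{\pm1},b_i^{\pm1},c_j^{\pm1}$ of total length at most $k$. In this case, \eqref{Eq:Filt} can be read for all $n$ at once from \eqref{Eq:FusIntro} and from the double brackets in \cite[Theorem 3.5]{F}.

\begin{exmp}
Let $G=\Sl_2$, $g=1$ and $m=0$. The traces $x,y,z$ of $a,b,ab$ have degrees $1,1,2$, and
\begin{equation*}
\Xb=\{z^2-xyz+t^2(x^2+y^2)=4t^4\}\subset\mathbb P(1,1,1,2)\,,
\end{equation*}
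with coordinates $(t,x,y,z)$. Adjunction gives $K_{\Xb}=\OO(-1)$. The boundary $\{t=z(z-xy)=0\}$ is a cycle of two rational curves, whose dual complex is a circle.
\end{exmp}

\begin{rem}
Let $G=\Gl_n$, and assume that the classes are generic and semisimple, with at least one of them regular. Refining Mellit's cell decomposition \cite{Me}, Su \cite{Su} proved that the dual boundary complex is homotopy equivalent to a sphere. The open cell of his decomposition is a torus. Theorem \ref{ThmDual}(4) thus shows that, for a dlt log Calabi--Yau compactification, the dual complex is PL homeomorphic to a sphere.
\end{rem}

\subsection{Multiplicative quiver varieties}

Let $Q$ be a finite quiver with vertex set $I$, and fix $(n_s)\in\mathbb N^I$ and $q\in(\C^\times)^I$. Take one block (B3) for each arrow, and fuse the factors $\Gl_{n_s}$ attached to each vertex $s$, as in \cite[\S6.7]{VdB1} and \cite[Theorem 3.3]{F}. The moment map has components
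\begin{equation*}
\Phi_s=\prod_{a}(1+aa^\ast)^{\epsilon(a)}\,,
\end{equation*}
where the ordered product runs over the arrows of the double quiver with tail $s$, and $\epsilon(a)=\pm1$ according to whether $a$ belongs to $Q$ or not. The reduction at $q$ is the affine multiplicative quiver variety of Crawley-Boevey and Shaw \cite{CBS}. It is normal by \cite[Theorem 5.4]{KS}, so the second case of Theorem \ref{ThmIntro} takes the following form.

\begin{cor}
Theorems \ref{ThmCY} and \ref{ThmDual} hold for every positive-dimensional connected component of an affine multiplicative quiver variety, with its reduced structure.
\end{cor}

\appendix

\section{Proof of Proposition \ref{PrLog} for the Van den Bergh space}\label{App:VdB}

We use the identities $g_1^{-1}a=ag_2^{-1}$ and $bg_1^{-1}=g_2^{-1}b$, together with $bg_1^{-1}a=1-g_2^{-1}$ and $ag_2^{-1}b=1-g_1^{-1}$. Setting $a'=g_1^{-1}a$ and $b'=bg_1^{-1}$, we have
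\begin{equation*}
\begin{pmatrix}1&a\\0&1\end{pmatrix}\begin{pmatrix}1&0\\b&1\end{pmatrix}
=\begin{pmatrix}1&0\\b'&1\end{pmatrix}\begin{pmatrix}g_1&0\\0&g_2^{-1}\end{pmatrix}\begin{pmatrix}1&a'\\0&1\end{pmatrix}\,.
\end{equation*}
Apply $\sigma$ to both sides. By Lemma \ref{LemSigma}, we get
\begin{equation}\label{Eq:AppA}
-\tr(da\wedge db)\equiv\sigma(\Phi)-\tr(g_2\,db'\,g_1\wedge da')\,.
\end{equation}
Differentiating $a'$ and $b'$ gives
\begin{equation*}
g_2\,db'\,g_1=db-b\,da\,b\,,\qquad da'=g_1^{-1}(da-a\,db\,a)g_2^{-1}\,.
\end{equation*}
So the last trace in \eqref{Eq:AppA} splits into four terms. Two of them are $-\tr(db\,a'\wedge db\,a')$ and $-\tr(da\,b'\wedge da\,b')$, which vanish. The other two add up to
\begin{align*}
&-\tr(g_1^{-1}da\,g_2^{-1}\wedge db)+\tr\big(da\,(1-g_2^{-1})\wedge db\,(1-g_1^{-1})\big)\\
&\qquad=\tr(da\wedge db)-\tr(g_1^{-1}da\wedge db)+\tr(g_2^{-1}db\wedge da)\,.
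\end{align*}
By \eqref{Eq:omV}, this is $\tr(da\wedge db)-2\omega$. Substituting in \eqref{Eq:AppA} yields $\sigma(\Phi)\equiv-2\omega$.

\section{Proof of Proposition \ref{PrExt} for conjugacy classes}\label{App:Class}

We adapt the classical argument for nilpotent orbits \cite{P}. Let $c=su$ be the Jordan decomposition, and let $L$ be the identity component of the centraliser $G_s$. Then $u\in L$. The Jacobson--Morozov theorem gives a grading $\mathfrak l=\bigoplus_i\mathfrak l_i$ with $\log u\in\mathfrak l_2$. Let $P\subset L$ be the parabolic subgroup with Lie algebra $\mathfrak l_{\geq0}$, and let $N=\exp\mathfrak l_{\geq2}$. The $P$-conjugacy class of $u$ is dense in $N$ \cite[Lemma 4.1.4]{CM}. We take
\begin{equation*}
\widetilde M=G\times_PsN\longrightarrow\overline C\,,\qquad[k,y]\longmapsto kyk^{-1}\,.
\end{equation*}
The characteristic polynomial is constant on $\overline C$, so taking the semisimple part is a morphism $\overline C\to G/G_s$. The smooth variety $\widetilde M$ is closed in $G/P\times_{G/G_s}\overline C$, and $G/P\to G/G_s$ is proper. Hence $\widetilde M\to\overline C$ is proper. It is dominant, so it is surjective.

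Write a general point of $sN$ as $y=pcp^{-1}$ with $p\in P$, and put $h=kp$ in \eqref{Eq:omC}. With $\kappa=k^{-1}dk$ and $\eta=p^{-1}dp$, we have $\theta=p^{-1}\kappa p+\eta$. Expanding gives
\begin{equation*}
-2\omega=\tr(\kappa\wedge y\kappa y^{-1})-\tr\big(\kappa\wedge(y^{-1}dy+dy\,y^{-1})\big)+\tr(\eta\wedge c\eta c^{-1})\,.
\end{equation*}
The form $\eta$ takes values in $\mathfrak l_{\geq0}$, while $c\eta c^{-1}-\eta$ takes values in $\mathfrak l_{\geq2}$. These two subspaces are orthogonal for the trace form, so the last term equals $\tr(\eta\wedge\eta)=0$. The remaining terms are regular on $G\times sN$. Since $G\times sN\to\widetilde M$ is smooth and surjective, the pullback of $\omega$ is regular on $\widetilde M$.

\end{document}
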